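# Eigenvalues of random matrices with weak anisotropic Gaussian noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a symmetric matrix is observed with small isotropic Gaussian noise, a repeated eigenvalue splits into a cluster governed by the Gaussian Orthogonal Ensemble (GOE). We show that in high dimension the local GOE law requires neither isotropy nor repeated eigenvalues. We consider $N\times N$ matrices $D=\bar D+\sigma W$ with a general mean, a general Gaussian covariance, and any noise level $N^{-1+\varepsilon}\le\sigma^2\le1$. The hypotheses are deterministic: the associated Dyson equation is regular, no single mode of the noise is large, and the noise mixes the nearby eigenvectors of the mean. No decay of correlations is assumed, and the covariance may have rank as low as $N^{1+\varepsilon}$. We prove that the covariance tensor becomes isotropic when it is written in neighbouring eigenvectors of $D$, and we deduce GOE statistics at fixed energy. As an application, the noise generated by $N^{1+\varepsilon}$ gradient directions already produces GOE statistics, although exact isotropy requires order $N^2$ directions.

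## 1. INTRODUCTION

Inference on a measured tensor is usually based on its eigenvalues and eigenvectors, and so depends on how noise acts on them. Gasbarra, Pajevic and Basser [7] described this action for isotropic Gaussian noise. They found GOE repulsion inside each eigenvalue cluster, and used spherical designs to achieve isotropy in diffusion tensor imaging. They also observed that a standard gradient table gives anisotropic noise, and they proposed extending the theory beyond full isotropy.

In fixed dimension the answer depends on the whole covariance. We prove that in high dimension, under general conditions, the local eigenvalue law loses this dependence.

### 1.1. GAUSSIAN MATRICES WITH GENERAL COVARIANCE

Every centred Gaussian real symmetric matrix has the form $W=\sum_k\xi_kA_k$, with independent standard Gaussian $\xi_k$ and deterministic real symmetric $A_k$. Its covariance tensor is $\mathbf c_{abcd}=\mathbb E\,W_{ab}W_{cd}$. The GOE matrix $W^0$ has
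$$\mathbf c^0_{abcd}=(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})/N .$$
We identify matrices with vectors of $\mathbb C^N\otimes\mathbb C^N$, so that $(P\otimes Q)B=PBQ^\top$. The tensor $\mathbf c$ defines two self-adjoint operators, the covariance and the self-energy:
$$\mathcal C=\sum_k|A_k\rangle\langle A_k|,\qquad \mathcal S=\sum_kA_k\otimes A_k,\qquad \mathcal S(B)=\mathbb E\,WBW .$$
We write $\langle B\rangle=N^{-1}\operatorname{Tr}B$, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_p$ for the unnormalized Schatten norms.

The notation $x\prec y$ means that for all fixed $\delta,L>0$ we have $x\le N^\delta y$ with probability at least $1-N^{-L}$ when $N$ is large. For positive matrices it refers to the semidefinite order. The symbols $\lesssim,\asymp$ hide constants independent of $N$.

### 1.2. REGULAR ENERGIES

Fix $\varepsilon\in(0,1)$ and $K\ge1$, and put $\Lambda=(\log N)^K$. Throughout,
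$$D=\bar D+\sigma W,\qquad \|\bar D\|\le N^K,\qquad N^{-1+\varepsilon}\le\sigma^2\le1 .$$

**Definition 1.1.** An energy $E\in[-K,K]$ is *regular* if there is a complex symmetric matrix $\Sigma$, with $Z=\operatorname{Im}\Sigma$ satisfying $K^{-1}\le Z\le K$, such that the matrices
$$M=(\bar D-E-\sigma^2\Sigma)^{-1},\qquad R=Z^{-1/2}\,|Z^{1/2}MZ^{1/2}|\,Z^{-1/2}$$
have the following properties.

* **(A)** $\|\mathcal S(M)-\Sigma\|\le N^{-\varepsilon}$, $\;K^{-1}\le\langle\operatorname{Im}M\rangle\le K$, and $\|\mathcal S(R)\|+\langle R\rangle\le\Lambda$.
* **(B)** $\|(R^{1/2}\otimes1)\,\mathcal C\,(R^{1/2}\otimes1)\|\le N^{-\varepsilon}$.
* **(C)** The operator $\sigma^2(R\otimes R)^{1/2}\mathcal S(R\otimes R)^{1/2}$ has at most one eigenvalue, counted with multiplicity, of modulus larger than $1-1/\Lambda$.

The density at $E$ is $\rho=\langle\operatorname{Im}M\rangle/\pi$.

**Remark.** Condition (A) says that $M$ approximately solves the matrix Dyson equation and that $E$ lies in the bulk. Since $\|R\|\le K\sigma^{-2}$, condition (B) holds when $K\|\mathcal C\|\le\sigma^2N^{-\varepsilon}$. It is a weighted form of the smallness assumption of Bandeira, Boedihardjo and van Handel [2]. The operator in (C) is the saturated self-energy of Ajanki, Erdős and Krüger [1]. Some such condition is needed to exclude direct sums of independent matrices.

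Section 2 states the main theorems. Section 3 verifies regularity for two classes of noise. The main theorems are proved in the Appendix.

## 2. EIGENVALUE AND EIGENVECTOR DISTRIBUTION

Let $\gamma_a$ and $\psi_a$ be the eigenvalues and orthonormal real eigenvectors of $D$.

### 2.1. Isotropy in the eigenbasis

**Theorem 2.1.** *Let $E$ be regular, let $I=\{a:|\gamma_a-E|\le K/N\}$, and put $\vartheta=\langle Z\operatorname{Im}M\rangle/\langle\operatorname{Im}M\rangle^2$. There is $c=c(\varepsilon)>0$ such that the following hold for large $N$.*

1. *$|I|\prec1$, and $\max_{a\in I}\langle x,\psi_a\rangle^2\prec\langle x,Rx\rangle/N$ for every deterministic $x\in\mathbb R^N$.*

2. *For every deterministic real symmetric $B$ with $\|B\|\le1$,*
$$\mathbb E\sum_{a,b\in I}\Big|\langle\psi_a,B\psi_b\rangle-\delta_{ab}\frac{\langle B\operatorname{Im}M\rangle}{\langle\operatorname{Im}M\rangle}\Big|^2\le N^{-c}.$$

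3. *The covariance tensor is isotropic on these eigenvectors:*
$$\mathbb E\sum_{a,b,a',b'\in I}\Big|N\sum_k\langle\psi_a,A_k\psi_b\rangle\langle\psi_{a'},A_k\psi_{b'}\rangle-\vartheta(\delta_{aa'}\delta_{bb'}+\delta_{ab'}\delta_{ba'})\Big|^2\le N^{-c}.$$

### 2.2. Local eigenvalue statistics

**Theorem 2.2.** *Suppose that every energy in a fixed open interval $J$ is regular, and fix $E\in J$. For every $k$ and every continuous compactly supported $O:\mathbb R^k\to\mathbb R$,*
$$\mathbb E\sum_{a_1,\dots,a_k\ \mathrm{distinct}}O\big(N\rho(\gamma_{a_1}-E),\dots,N\rho(\gamma_{a_k}-E)\big)$$
*has the same limit, as $N\to\infty$, as the corresponding expression for the GOE at $E=0$, $\rho=1/\pi$.*

**Remark.** For isotropic noise, universality down to $\sigma^2=N^{-1+\varepsilon}$ is the theorem of Landon, Sosoe and Yau [8], which we use in the last step. The exponent $-1$ cannot be lowered even in that case; see von Soosten and Warzel [10]. Eigenvectors under weak Wigner noise were studied by Benigni [3].

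For correlated noise, bulk universality was proved in [1, 4, 6]. Those works take $\sigma=1$ and assume decaying correlations. Their universality arguments also use a lower bound on the covariance, so that the noise contains a GOE component. Theorem 2.2 needs none of these assumptions. The theory of [2] allows an arbitrary covariance, but it concerns scales much larger than the eigenvalue spacing. Band matrices, treated in [12, 5], have no GOE component but have independent entries.

**Remark.** The proof adds the noise in finitely many increments and follows resolvents along characteristics, a technique also used in [10, 12]. Each increment narrows the relevant spectral window. The difficulty is to show that the covariance stays small as the window shrinks.

The key observation is that a spectral gap for $\mathcal S$ gives, by interpolation, a contraction of $\mathcal S\otimes\mathrm{id}$ in every Schatten norm. This controls the fluctuations of the covariance operator itself (Lemma A.3). A small covariance in turn preserves the gap, and the induction closes.

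Using eigenvector equidistribution to insert a GOE component is an idea from the theory of band matrices [11]. A comparison of covariance tensors in the eigenbasis is also used, for the Anderson model, in [13].

## 3. SMALL NOISE AND GRADIENT DESIGNS

In this section we assume that

$$\text{every interval of length }\eta\ge\sigma^2\text{ contains at most }KN\eta\text{ eigenvalues of }\bar D. \tag{3.1}$$

This is no restriction when $\sigma=1$. In the proofs below, $\varepsilon$ and $K$ may be replaced by other constants.

### 3.1. Flat noise

**Corollary 3.1.** *Assume (3.1), $\|\mathcal C\|\le\sigma^2N^{-\varepsilon}$, and $K^{-1}\langle B\rangle\le\mathcal S(B)\le K\langle B\rangle$ for all complex $B\ge0$. Suppose that for each $E\in J\subset[-K,K]$ the equation $M^{-1}=\bar D-E-\sigma^2\mathcal S(M)$ has a symmetric solution with $\operatorname{Im}M>0$ and $K^{-1}\le\langle\operatorname{Im}M\rangle\le K$. Then the conclusions of Theorems 2.1 and 2.2 hold on $J$.*

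*Proof.* Take $\Sigma=\mathcal S(M)$, so that $Z\asymp1$. Condition (B) is immediate. Let
$$D_0=Z^{-1/2}(\bar D-E-\sigma^2\operatorname{Re}\Sigma)Z^{-1/2},\qquad w_0=|D_0-i\sigma^2|^{-1},\qquad q=1+\langle w_0\rangle .$$
Then $\|\Sigma\|+\|\mathcal S(R)\|+\langle R\rangle\lesssim q$.

For $\eta\ge\sigma^2$, consider the fraction of eigenvalues of $D_0$ in $[-\eta,\eta]$. It is $O(\eta+\sigma^2q)$ by (3.1) and the min-max principle. It is also $O(\eta^2/\sigma^2)$, because $\sigma^2\langle w_0^2\rangle\asymp\langle\operatorname{Im}M\rangle$. Summing over dyadic $\eta$ gives $q\lesssim\log N+\sqrt q$, which proves (A).

The operator $F$ in (C) fixes a positive definite matrix $f$ with $\|f\|_2=1$ (see Section A.4). By flatness, $F-c|f\rangle\langle f|$ preserves positivity for some constant $c>0$. This map is self-adjoint and has the positive definite eigenvector $f$, so its norm is $1-c$. This proves (C). ∎

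### 3.2. Gradient tables

An error in the measurement along a unit vector $u$ contributes a multiple of $uu^\top$ to the score of the tensor parameter. For directions $u_1,\dots,u_L$ with independent errors of equal variance, the normalized traceless part of the total is
$$W=\sqrt{N/L}\,\sum_{k=1}^L\xi_k\,(u_ku_k^\top-1/N). \tag{3.2}$$
Its covariance has rank at most $L$. It can therefore be isotropic only if $L\ge N(N+1)/2-1$.

**Corollary 3.2.** *Assume (3.1). Suppose that for each $E\in J\subset[-K,K]$ the equation $\mu=\langle(\bar D-E-\sigma^2\mu)^{-1}\rangle$ has a solution with $\operatorname{Im}\mu\ge1/K$. Draw $L$ independent uniform directions, with $N^{1+\varepsilon}\le L\le N^K$. With probability tending to one, the resulting table is such that the conclusions of Theorems 2.1 and 2.2 hold on $J$ for the noise (3.2).*

*Proof.* Take $\Sigma=\mu$, so that $R=|M|$. By (3.1), $\operatorname{Im}\mu\lesssim1$ and $\langle R\rangle\lesssim\log N$. Put $P_k=u_ku_k^\top$ and $a=N/L+1/(N\sigma^2)$.

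The matrix Chernoff inequality gives $\|(N/L)\sum_kP_k-1\|\prec\sqrt a$. For $B=M,R$, concentration on the sphere gives $|\langle u_k,Bu_k\rangle-\langle B\rangle|\prec\|B\|_2/N\lesssim\sqrt a$. Since
$$\mathcal S(B)=(N/L)\sum_k\langle u_k,Bu_k\rangle P_k+O(\|B\|/N),$$
condition (A) follows.

The operator in (B) is a sum of independent positive rank-one terms, each of norm $\prec N/L$. Its mean has norm at most $2\|R\|/N$. By truncation and the matrix Chernoff inequality, its norm is $\prec a$.

Finally, $P_k\otimes P_k=|P_k\rangle\langle P_k|$. So, up to $O(1/N)$, the operator $\mathcal S$ equals $\sum_k|A_k+(NL)^{-1/2}1\rangle\langle A_k+(NL)^{-1/2}1|$. By the bound just proved, the operator in (C) is within $O_\prec(\sqrt a)$ of rank one. A net in $E+\sigma^2\mu$ makes these estimates uniform on $J$. ∎

## 4. CONCLUSION

In high dimension, GOE repulsion does not have to be built into the experimental design. It appears under strongly anisotropic and degenerate noise, down to the same noise level as in the isotropic case, because the eigenvectors of the observed matrix average the anisotropy away.

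The results are asymptotic in $N$ and give no finite-sample statement for $N=3$. They are also limited to Gaussian noise and to the bulk. For a general covariance, regularity remains a deterministic property that has to be checked.

## APPENDIX. PROOF OF THEOREMS 2.1 AND 2.2

### A.1. Conventions and normal form

All quantities below have polynomially bounded moments and polynomially bounded Hölder norms in their parameters. Hence $\prec$ passes to conditional expectations, and it holds simultaneously in the parameters by a net argument. In $r^{-C}$ the constant $C$ is absolute.

**Lemma A.1.** *Let $F(\xi)$ be a smooth matrix-valued function of polynomial dimension, and let $p\in[2,\infty]$ be fixed. If*
$$\Big\|\sum_k\partial_kF\,\partial_kF^*\Big\|_{p/2}+\Big\|\sum_k\partial_kF^*\,\partial_kF\Big\|_{p/2}\prec s^2,$$
*then $\|F-\mathbb EF\|_p\prec s$.*

*Proof.* The Maurey–Pisier inequality bounds each moment of $\|F-\mathbb EF\|_p$ by that of $\frac\pi2\|\sum_k\xi'_k\partial_kF\|_p$, where $\xi'$ is an independent copy of $\xi$. Apply the noncommutative Khintchine inequality in $\xi'$. Both inequalities can be found in [9]. For $p=\infty$, use arbitrarily large finite $p$. ∎

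Fix a regular energy and put $T=Z^{-1/2}$. Until Section A.6, the letters $W,\Sigma,M$ denote $TWT$, $T\Sigma T$ and $T^{-1}MT^{-1}$. With $\tau_0=\sigma^2$ and $D_0=T(\bar D-E)T-\tau_0\operatorname{Re}\Sigma$, we have
$$\operatorname{Im}\Sigma=1,\qquad M=(D_0-i\tau_0)^{-1}.$$
Up to constants, conditions (A)–(C) hold with $R$ replaced by $w_0=|M|$. Set
$$Y_t=D_0+t\operatorname{Re}\Sigma+\sqrt t\,W,\qquad \theta=1/\langle\operatorname{Im}M\rangle,$$
so that $Y_{\tau_0}=T(D-E)T$.

Let $p\ge 2$ be a fixed exponent, chosen later. To a real symmetric $H$ and a scale $\tau$ we attach
$$w=|H-i\tau|^{-1},\qquad n=N\tau,\qquad \hat B=w^{-1/2}Bw^{-1/2},\qquad \tilde A_k=\sqrt\tau\,w^{1/2}A_kw^{1/2}.$$
Let $\tilde{\mathcal C}$ and $\tilde{\mathcal S}$ be formed from the $\tilde A_k$, and put
$$\Pi=\frac{\theta\tau}N|w\rangle\langle w|,\qquad \Gamma=\tilde{\mathcal S}-\Pi,\qquad \mathcal K=(w^{1/2}\otimes1)\,\mathcal C\,(w^{1/2}\otimes1).$$
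The two quantities that we follow are
$$\alpha=\|\mathcal K\|_p,\qquad \beta=\|\Gamma\|.$$
Since $\tau w\le1$, we have $\|\tilde{\mathcal C}\|\le\alpha$, that is,
$$\sum_k|\operatorname{Tr}\tilde A_kB|^2\le\alpha\|B\|_2^2 . \tag{A.1}$$
We also use the elementary bounds
$$w\asymp\sum_{j\ge0}\operatorname{Im}(H-i2^j\tau)^{-1},\qquad \|\mathcal S(B)\|\le\|\mathcal S(w)\|\,\|\hat B\| . \tag{A.2}$$

### A.2. One increment of noise

Let $H$ be independent of $W$ and of polynomially bounded norm. Assume that, for a deterministic $a$,
$$\|\mathcal S(w)\|+\langle w\rangle\prec1,\qquad \alpha+1/n\prec a .$$
Then $\tilde{\mathcal S}$ and $\Pi$ are completely positive maps with $\|\tilde{\mathcal S}(1)\|+\|\Pi(1)\|\prec1$.

Let $0<r\le1$ and $t\in[\tau/2,\tau]$. For $0\le u\le t$, $|z|\lesssim\tau$ and $\operatorname{Im}z\gtrsim r\tau$, define
$$H_u=H+u\operatorname{Re}\Sigma+\sqrt u\,W,\qquad G=G_u(z)=\big(H_u-z-i(t-u)\big)^{-1}.$$
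Thus $\|\hat G_0\|\lesssim1$ and $\partial_k\hat G=-\sqrt{u/\tau}\,\hat G\tilde A_k\hat G$. We write $\mathbb E_W$ for the expectation given $H$. A subscript $+$ refers to the pair $(H_t,r\tau)$, while hats always refer to the old weight $w$.

**Lemma A.2.** *We have $\|\hat G\|\prec1/r$ and $\hat w_+\prec1/r$. For every fixed $\delta\ge0$,*
$$\hat w_+\prec N^\delta+\sum_\eta\operatorname{Im}\hat G_t(i\eta), \tag{A.3}$$
*where $\eta$ runs over the numbers $2^jr\tau\le N^{-\delta}\tau$, $j\ge0$.*

*Proof.* Let $g(\zeta)=(H_u-\zeta)^{-1}$ with $|\operatorname{Re}\zeta|\lesssim\tau$, and fix $c>0$.

Suppose first that $\operatorname{Im}\zeta\ge N^c\tau$. Then $w'=|H-\zeta|^{-1}\lesssim w$, and Lemma A.1 gives $\|w'^{1/2}(H_u-H)w'^{1/2}\|\prec N^{-c/2}$. By a Neumann series, $g(\zeta)=w'^{1/2}O(1)w'^{1/2}$.

For smaller $\operatorname{Im}\zeta$, take $\zeta'=iN^c\tau$ in the identity
$$g(\zeta)=g(\zeta')+(\zeta-\zeta')g(\zeta')^2+(\zeta-\zeta')^2g(\zeta')g(\zeta)g(\zeta').$$
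As $c$ is arbitrary, $\|\hat g(\zeta)\|\prec1+\tau/\operatorname{Im}\zeta$ in both cases. Now use (A.2). Its terms beyond a large power of $N$ are summed by means of $\|g(i\eta)\|\le1/\eta$. ∎

Let $\operatorname{Tr}_1$ be the partial trace over the first tensor factor.

**Lemma A.3.** *(a) We have $\|\mathcal S(G)-\mathbb E_W\mathcal S(G)\|\prec ar^{-2}$. For deterministic $x$, we have $|\langle x,(G-\mathbb E_WG)x\rangle|\prec\sqrt a\,r^{-2}\langle x,wx\rangle$.*

*(b) For $P\ge0$ on $\mathbb C^N\otimes\mathbb C^N$, let $\Psi(P)=\sum_k(\tilde A_k\otimes1)P(\tilde A_k\otimes1)$. Then*
$$\|\Psi(P)\|\le\alpha\|\operatorname{Tr}_1P\|,\qquad \|\Psi(P)\|_p\prec\beta^{2/p}\|P\|_p+\frac{N^{2/p}}n\|\operatorname{Tr}_1P\| . \tag{A.4}$$

*(c) The operators $\tilde{\mathcal S}^2$, $\Pi^2$ and $\Gamma^2$ have partial traces of norm $\prec a$.*

*Proof.* (a) Put $B_l=w^{1/2}A_l$, so that $\mathcal S(G)=\sum_lB_l^\top\hat GB_l$. For a unit vector $x$, apply (A.1) to each coordinate of $\partial_k\mathcal S(G)x$:
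$$\sum_k|\partial_k\mathcal S(G)x|^2\le\alpha\|\hat G\|^4\sum_{l,l'}\langle B_lx,B_{l'}x\rangle\operatorname{Tr}(B_l^\top B_{l'})\le\alpha\|\hat G\|^4\,\|\mathcal K\|\,\|\mathcal S(w)\| .$$
The derivatives are symmetric matrices, so Lemma A.1 applies. The second bound follows directly from (A.1) and Lemma A.1.

(b) Write $P=\sum_l|Q_l\rangle\langle Q_l|$. By (A.1),
$$\langle B,\Psi(P)B\rangle=\sum_{k,l}|\operatorname{Tr}\tilde A_kBQ_l^*|^2\le\alpha\|B\|_2^2\,\Big\|\sum_lQ_l^*Q_l\Big\|,$$
which is the first bound.

For the second, regard $\Gamma$ and $\Pi$ as maps on matrices, so that $\Psi=\Gamma\otimes\mathrm{id}+\Pi\otimes\mathrm{id}$. The map $\Gamma\otimes\mathrm{id}$ has norm $\beta$ for the Hilbert–Schmidt norm. By complete positivity of $\tilde{\mathcal S}$ and $\Pi$, it has norm $\prec1$ for the operator norm. Riesz–Thorin interpolation gives norm $\prec\beta^{2/p}$ for $\|\cdot\|_p$. The remaining term satisfies
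$$0\le(\Pi\otimes\mathrm{id})P=\frac{\theta\tau}N\,w\otimes\operatorname{Tr}_1\big((w\otimes1)P\big)\le\frac\theta n\,1\otimes\operatorname{Tr}_1P .$$

(c) We have $\operatorname{Tr}_1\tilde{\mathcal S}^2=\sum_{k,l}\operatorname{Tr}(\tilde A_k\tilde A_l)\tilde A_k\tilde A_l\le\alpha\,\tilde{\mathcal S}(1)$. Also $\|\Pi\|\prec1$ and $\operatorname{Tr}_1\Pi\le\theta/n$. Finally, $\Gamma^2\le2\tilde{\mathcal S}^2+2\Pi^2$. ∎

Part (b) will be used as follows. Suppose that $P\ge0$ depends only on $H$, and let $F=P^{1/2}(\hat G\otimes1)P^{1/2}$. Then
$$\Big\|\sum_k\partial_kF\,\partial_kF^*\Big\|_{p/2}\le\|\hat G\|^2\,\|P\|_p\,\|\Psi(P')\|_p,\qquad P'=(\hat G\otimes1)P(\hat G^*\otimes1). \tag{A.5}$$
Here $\|P'\|_p\le\|\hat G\|^2\|P\|_p$ and $\operatorname{Tr}_1P'\le\|\hat G\|^2\operatorname{Tr}_1P$. The same holds for $p=\infty$, and for $F^*$ in place of $F$.

**Lemma A.4.** *Suppose that $\|\mathcal S(G_0)-\Sigma\|\prec e$, and that $e'=e+ar^{-3}\le N^{-c}$ for some $c>0$. Suppose also that, uniformly in $Q$ and $u$,*
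$$\|Q\|\prec\|Q-u\mathcal S(G_0QG_0)\|. \tag{A.6}$$
*Then for $0\le u\le t$,*
$$\|\mathcal S(G_u)-\Sigma\|+\|\mathbb E_W\hat G_u-\hat G_0\|+n^{-1/2}\|\mathbb E_W\hat G_u-\hat G_0\|_2\prec e' .$$

*Proof.* Gaussian integration by parts gives $\mathbb E_WG=G_0+uG_0\,\mathbb E_W[(\mathcal S(G)-\Sigma)G]$. Put $Q=\mathbb E_W\mathcal S(G)-\Sigma$ and $U=uw^{1/2}Qw^{1/2}$. By Lemma A.3(a),
$$\mathbb E_W\hat G=\hat G_0+\hat G_0U\,\mathbb E_W\hat G+O_\prec(ar^{-3}). \tag{A.7}$$
As long as $\|Q\|\le N^{-c/2}$, we can iterate once and apply $\mathcal S$, using (A.2):
$$Q=u\mathcal S(G_0QG_0)+O_\prec(e'+\|Q\|^2).$$
By (A.6), this improves the bound to $\|Q\|\prec e'$. That bound holds at $u=0$, so by continuity it holds for all $u$.

The operator norm estimates now follow from (A.7) and Lemma A.3(a). For the Hilbert–Schmidt estimate, use the same identity together with $\|\tau w^{1/2}Bw^{1/2}\|_2\le\tau\|w\|_2\|B\|\prec\sqrt n\,\|B\|$. ∎

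### A.3. Induction on the scale

Let $C_1,C_2$ be large absolute constants, and put $\varepsilon_1=\varepsilon/C_1$. Given $0<\kappa<\varepsilon_1$, fix $p\ge8/\kappa$ and $r=N^{-\kappa/(C_2p)}$. Define
$$\tau_1=N^{-\varepsilon_1}\tau_0,\qquad \tau_{j+1}=r\tau_j,\qquad n_j=N\tau_j,$$
and stop at the last index $j_\kappa$ with $n_j\ge N^\kappa$. Put
$$a_j=N^{-\varepsilon/2}+r^{-4}N^{2/p}/n_j,\qquad e_j=N^{-\varepsilon_1}+r^{-4}\sqrt{a_j}.$$
Then $e_j\lesssim N^{-\kappa/4}$ and $r^{-C}e_j^{1/p}\le1$. The number of steps is bounded, so the losses hidden in $\prec$ do not accumulate.

**Proposition A.5.** *For $1\le j\le j_\kappa$ and $s\in[\tau_0-2\tau_j,\tau_0]$, the pair $(Y_s,\tau_j)$ satisfies*
$$\|\mathcal S(w)\|\prec1,\qquad \langle x,wx\rangle\prec\langle x,w_0x\rangle,\qquad \alpha\prec a_j,\qquad \beta\prec e_j$$
*for deterministic real $x$. Moreover, for $G=(Y_s-z)^{-1}$ with $|z|\lesssim\tau_j\lesssim\operatorname{Im}z$,*
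$$\|\mathcal S(G)-\Sigma\|\prec e_j,\qquad |\langle x,(G-M)x\rangle|\prec e_j\langle x,w_0x\rangle . \tag{A.8}$$

*Proof of the step from $j$ to $j+1$.* Use Section A.2 with $t=\tau=\tau_j$, $a=a_j$ and $e=e_j$. Take $H$ distributed as $Y_{s-\tau}$, so that $H_t$ is distributed as $Y_s$.

*Resolvent bounds.* We verify (A.6). Let $Q=u\mathcal S(G_0QG_0)+B$ and $U=uw^{1/2}Qw^{1/2}$. Then
$$U=\frac u\tau(\Gamma+\Pi)(\hat G_0U\hat G_0)+O(\|B\|).$$
Cauchy's formula and (A.8) give $\|\mathcal S(G_0^2)\|\prec e/\tau$. Since $\mathcal S$ is self-adjoint,
$$|\langle G_0^2Q\rangle|\le|\langle\mathcal S(G_0^2)\,uG_0QG_0\rangle|+|\langle G_0^2B\rangle|\prec(e\|U\|+\|B\|)/\tau .$$
Hence $\Pi(\hat G_0U\hat G_0)=\theta\tau u\langle G_0^2Q\rangle\,w$ has norm $\prec e\|U\|+\|B\|$. Interpolating as in Lemma A.3, for any fixed $q\ge2$ we get
$$\|U\|_q\prec e^{2/q}\|U\|_q+N^{1/q}(e\|U\|+\|B\|).$$
For large $q$ the terms containing $U$ can be absorbed. Since $q$ is arbitrary, $\|U\|\prec\|B\|$, and so $\|Q\|\prec\|B\|$.

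Lemmas A.4 and A.3(a) now give (A.8), with $e_{j+1}$, for every $G_u(z)$ of the increment. They also give $\|\mathbb E_W\hat G\|\prec1$. The two bounds on $w_+$ follow from (A.3) with $\delta=0$.

*The covariance.* We have $\alpha_+=\|\mathcal K^{1/2}(\hat w_+\otimes1)\mathcal K^{1/2}\|_p$ and $\operatorname{Tr}_1\mathcal K=\mathcal S(w)$. Insert (A.3). The means contribute $\prec a$. The fluctuations are bounded by Lemma A.1, (A.5) and the second inequality in (A.4). Therefore
$$\alpha_+\prec a+r^{-2}\big(a^2e^{2/p}+aN^{2/p}/n\big)^{1/2}\lesssim a .$$

*The gap.* Let $V=w^{-1/2}w_+^{1/2}$. Then $VV^*=\hat w_+\prec1/r$ and $\Gamma_+=r(V\otimes V)^*\Gamma(V\otimes V)$. Put $P=|\Gamma|\,\mathbf 1(|\Gamma|>a)$. Then $\pm\Gamma\le a+P$, and $\|\operatorname{Tr}_1P\|\le\|\operatorname{Tr}_1\Gamma^2\|/a\prec1$. Bounding the second tensor factor by its norm gives
$$\beta_+\prec a/r+\|P^{1/2}(\hat w_+\otimes1)P^{1/2}\|\prec a/r+e+r^{-2}\sqrt a .$$
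The last inequality uses (A.3), (A.5) with $p=\infty$, and the first inequality in (A.4). ∎

### A.4. The first scale

It remains to prove Proposition A.5 for $j=1$. Use Section A.2 with
$$H=D_0,\qquad \tau=\tau_0,\qquad t=s,\qquad a=N^{-\varepsilon+2/p},$$
and, in this section only, $r=N^{-\varepsilon_1}$. Our choice of $C_1$ ensures $\sqrt a\,r^{-C}\le r$.

Here $O=\hat M$ is unitary, $\operatorname{Im}M=\tau w^2$, and $\Pi$ is the orthogonal projection onto $f=w/\|w\|_2$. Condition (A) gives $\mathcal S(\operatorname{Im}M)=1+O(N^{-\varepsilon})$, and hence $\|\Gamma f\|_2\lesssim N^{-\varepsilon}$. If the Dyson equation holds exactly, then $\tilde{\mathcal S}f=f$. The operator in (C) is orthogonally conjugate to $\tilde{\mathcal S}$, so $\beta\le1-1/(2\Lambda)$.

*Stability.* For $\lambda\in[0,1]$ put $\mathcal A=\lambda\tilde{\mathcal S}(O\otimes O)$. Suppose that $\|B\|_2=1$ and $\|B-\mathcal AB\|_2\le h$, where $h\ge N^{-\varepsilon}$. By the gap, both $OBO$ and $B$ lie within $O(\sqrt{\Lambda h})$ of the same unimodular multiple of $f$. On the other hand, Hölder's inequality gives
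$$\|OfO-f\|_2^2=4\tau^2\frac{\langle w^4\rangle}{\langle w^2\rangle}\ge4\frac{\tau^2\langle w^2\rangle^2}{\langle w\rangle^2}\gtrsim\Lambda^{-2}.$$
Therefore
$$\|(1-\mathcal A)^{-1}\|\lesssim\Lambda^3. \tag{A.9}$$

The map $\mathcal T(Q)=\lambda\tau\mathcal S(MQM)$ is conjugate to $\mathcal A$ through $Q\mapsto w^{1/2}Qw^{1/2}$, which has polynomial condition number. Suppose that $\lambda\le1-N^{-\varepsilon/2}$. Then $\mathcal A$ is a contraction for $\|\cdot\|_2$. Also $\mathcal T$ is a contraction for $\|\cdot\|$, since its norm is at most $\lambda\|\mathcal S(\operatorname{Im}M)\|$.

By (A.9) and the parallelogram law, $\|(1+\mathcal A)/2\|\le1-c\Lambda^{-6}$. Thus the powers of $(1+\mathcal T)/2$ have norm at most $1$, and at most $1/2$ after $O(\Lambda^7)$ steps. It follows that $(1-\mathcal T)^{-1}$ has norm $O(\Lambda^7)$.

For $|z|\le N^{-\delta}\tau$ we have $\|\hat G_0-O\|\lesssim|z|/\tau$. Replacing $M$ by $G_0$, and allowing all $\lambda\le1$, are therefore polynomially small perturbations. This proves (A.6).

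Lemma A.4 now applies with $e=|z|/\tau$. Together with Lemma A.3(a), it gives (A.8). Since $\delta>0$ is arbitrary, (A.3) gives the two bounds on $w_+$. Also $\alpha_+\prec a/r\le a_1$.

*The gap.* Let $P=|\Gamma|\,\mathbf 1(|\Gamma|>r^2)$. Let $G$ be $G_t(i\eta)$ or its conjugate, and let $G'$ be $G_t(i\eta')$ or its conjugate, with $\eta,\eta'$ as in (A.3). Put $\mathcal G=\hat G\otimes\hat G'$ and $e=(\eta+\eta')/\tau$. We claim that
$$\|P^{1/2}\mathcal GP^{1/2}\|\prec1. \tag{A.10}$$

Let $L,L'\in\{\Gamma,\Pi,\tilde{\mathcal S},P^{1/2}\}$. These operators commute with the exchange of tensor factors, and their squares have partial traces $\prec ar^{-2}$. By Lemma A.1 and the first inequality in (A.4), $L\mathcal GL'$ is within $O_\prec(ar^{-C})$ of its mean. The same holds when one resolvent is replaced by a bounded deterministic matrix.

Write $G=(H_t-z)^{-1}$, and define
$$O_1=w^{-1/2}\big(H+t\operatorname{Re}\Sigma-z-t\,\mathbb E\mathcal S(G)\big)^{-1}w^{-1/2}.$$
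Define $O_2$ from $G'$ in the same way. Each of them equals $O$ or $\bar O$ up to $O_\prec(e)$. We have
$$\hat G=O_1-O_1w^{1/2}\big(\sqrt t\,W+t\,\mathbb E\mathcal S(G)\big)w^{1/2}\hat G .$$
Tensor this identity with $\hat G'$ and integrate by parts. With $\lambda=t/\tau$ and $\mathcal O=O_1\otimes O_2$, Lemma A.3(a) gives
$$\mathbb E\mathcal G=\mathcal O+\lambda\,\mathbb E[(O_1\otimes\hat G')\tilde{\mathcal S}\mathcal G]+O_\prec(ar^{-C}).$$
Here we used $\mathbb E\hat G'=O_2+O_\prec(ar^{-C})$, which follows in the same way. Multiplying by $L$ and using the concentration of $L(O_1\otimes\hat G')\tilde{\mathcal S}$, we obtain
$$L\,\mathbb E\mathcal G=L\mathcal O\,(1+\lambda\tilde{\mathcal S}\,\mathbb E\mathcal G)+O_\prec(ar^{-C}). \tag{A.11}$$

If the two spectral parameters lie in the same half-plane, take $L=\tilde{\mathcal S}$. By (A.9), $\|\tilde{\mathcal S}\,\mathbb E\mathcal G\|\prec1$. Taking $L=P^{1/2}$ then proves (A.10).

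If they lie in opposite half-planes, then $\mathcal Of=f+O_\prec(e)$, so $\|L\mathcal O\Pi\|\prec e$ for $L=\Gamma$ and $L=P^{1/2}$. The resolvent identity, Lemma A.4 and $\|\hat G_0-\hat G_0'\|_2\lesssim\tau\|w\|_2\asymp\sqrt n$ give
$$\|\Pi\,\mathbb E\mathcal G\|=\frac{\|\mathbb E(\hat G-\hat G')\|_2}{(\eta+\eta')\|w\|_2}\prec\frac1e .$$
Write $\tilde{\mathcal S}=\Gamma+\Pi$ in (A.11). The choice $L=\Gamma$ and the gap give $\|\Gamma\,\mathbb E\mathcal G\|\prec1$. The choice $L=P^{1/2}$ then proves (A.10).

By (A.3), (A.10) and its simpler version with one resolvent,
$$\beta_+\le r\cdot r^2\|\hat w_+\|^2+r\|P^{1/2}(\hat w_+\otimes\hat w_+)P^{1/2}\|\prec rN^{2\delta}.$$
Since $\delta$ is arbitrary, Proposition A.5 is proved. ∎

### A.5. Loss of anisotropy

For a real tensor $X$ with $k\in\{2,4\}$ indices, let $\|X\|_w^2=\langle X,w^{\otimes k}X\rangle$. Let $X_{ij}[B]$ be the contraction of its indices $i,j$ with a matrix $B$.

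**Lemma A.6.** *In a step of Section A.3, if $X$ depends only on $H$, then*
$$\mathbb E_W\|X\|_{w_+}^2\prec\|X\|_w^2+r^{-C}\frac\tau N\sup\mathbb E_W\|X_{ij}[GG']\|_w^2, \tag{A.12}$$
$$\mathbb E_W\|X\|_{w_+}^2\prec r^{-k/2}\|X\|_w^2 . \tag{A.13}$$
*The supremum is over $i<j$, over $u$, and over $G,G'$ among the $G_u(i\eta)$ and their conjugates, with $\eta$ as in (A.3).*

*Proof.* Write $e=e_{j+1}$. By (A.3) it suffices to bound $\mathbb E_W\langle X,(Q_1\otimes\dots\otimes Q_k)X\rangle$ at $u=\tau$, where each $Q_i$ is $w$ or $\operatorname{Im}G_u(i\eta_i)$. At $u=0$ this is $O(\|X\|_w^2)$. Differentiate in $u$.

A derivative acting on one factor replaces $G$ by $G(\mathcal S(G)-\Sigma)G$, and contributes $\prec r^{-C}e\|X\|_w^2/\tau$. A pair of factors gives terms of the form $\tau^{-1}(\hat G\otimes\hat G')(\Gamma+\Pi)(\hat G\otimes\hat G')$. The part with $\Gamma$ obeys the same bound. The part with $\Pi$ is $\prec r^{-C}N^{-1}\|X_{ij}[GG']\|_w^2$. Integration over $u$ proves (A.12). The same proof applies when the entries of $X$ lie in a Hilbert space.

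For $k=2$, (A.13) follows from $w_+\prec w/r$ and $\mathbb E_Ww_+\prec w$.

For $k=4$, work in the eigenbasis of $H$ and write $X=X'+X''$, where $X''$ is the part in which the first two indices are equal. For each part, we use $w_+\prec w/r$ on two indices and (A.12) on the other two. We must check that the contraction term is negligible. Note that $\widehat{GG'}=\hat Gw\hat G'$ has norm $\prec r^{-2}/\tau$.

For $X''$ we contract the indices $1$ and $3$. Only one summation remains, so by Cauchy–Schwarz the contraction term is $\prec r^{-C}\|X\|_w^2/n$.

For $X'$ we contract the indices $1$ and $2$. By (A.1) and the Gaussian Poincaré inequality, the variance contributes $\prec r^{-C}a\|X\|_w^2/n$. For the mean, note that $GG'$ is a divided difference of resolvents, and that $\hat G_0$ is diagonal. By Lemma A.4 and Cauchy's formula, the off-diagonal part of $\mathbb E_W\widehat{GG'}$ has Hilbert–Schmidt norm $\prec e\sqrt n/(r\tau)$. The mean therefore contributes $\prec r^{-C}e^2\|X\|_w^2$. ∎

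**Proposition A.7.** *Let $w=|Y_{\tau_0}-i/N|^{-1}$, and let $B$ be deterministic, real symmetric and bounded. Then $\|\mathcal S(w)\|\prec1$, $\langle x,wx\rangle\prec\langle x,w_0x\rangle$, and*
$$\mathbb E\|B-\theta\langle B\operatorname{Im}M\rangle\|_w^2+\mathbb E\|\mathbf c-\theta\mathbf c^0\|_w^2\prec N^{2-\varepsilon_1}.$$

*Proof.* Let $X=B-\theta\langle B\operatorname{Im}M\rangle$ for $k=2$, and $X=N(\mathbf c-\theta\mathbf c^0)$ for $k=4$. Let $d_j$ be the supremum of $(\tau_j/N)^{k/2}\,\mathbb E\|X\|_w^2$ over the pairs $(Y_s,\tau_j)$ of Proposition A.5. For $k=2$ we have $d_1\prec1$. For $k=4$ we have $d_1\prec n_1$, because $\|\tilde{\mathcal C}\|_2^2\le\alpha\operatorname{Tr}\tilde{\mathcal C}\prec n$.

By (A.8) and the choice of $\theta$, each of $\langle XG\rangle$ (for $k=2$) and $\mathcal S(G)-\theta\langle G\rangle$ equals a *real* constant up to $O_\prec(e_{j+1})$. Their divided differences are therefore $O_\prec(e_{j+1}/(r\tau))$, even between opposite half-planes.

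For $k=4$, the contractions of $X/N$ with $GG'$ are
$$\mathcal S(GG')-\theta\langle GG'\rangle-\theta GG'/N\qquad\text{and}\qquad\mathcal C(GG')-2\theta GG'/N .$$
We have
$$\|\mathcal C(GG')\|_w+\|GG'/N\|_w\prec\frac a\tau\|\hat Gw\hat G'\|_2,\qquad \|w\|_2^2\prec N/\tau .$$
So for both values of $k$, (A.12) gives
$$d_{j+1}\prec r^{k/2}d_j+r^{-C}e_{j+1}^2 .$$

Use this recursion up to the last $j$ with $n_j\ge N^{\varepsilon/8}$. In that range $e_j\lesssim N^{-\varepsilon_1}$, and $n_1\ge N^{\varepsilon-\varepsilon_1}$. At that index,
$$d_j\prec n_j^2/n_1+r^{-C}N^{-2\varepsilon_1}\lesssim N^{-\varepsilon_1}.$$
From there on, (A.13) gives $d_{j+1}\prec d_j$.

Passing from $\tau_{j_\kappa}$ to $1/N$ increases $w$ by a factor at most $N^{2\kappa}$. Since $\kappa$ is arbitrary and $\varepsilon_1$ does not depend on it, the claims follow. ∎

### A.6. Proof of Theorem 2.1

We return to the original meaning of $W$, $\Sigma$ and $M$. Put $Y=Y_{\tau_0}$ and
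$$g(z)=(D-E-z)^{-1}=T(Y-zT^2)^{-1}T,\qquad v=|g(i/N)|.$$
Since $T\asymp1$, the resolvent identity gives $\operatorname{Im}(Y-i\eta T^2)^{-1}\asymp\operatorname{Im}(Y-i\eta)^{-1}$. By (A.2), $v\asymp TwT$, with $w$ as in Proposition A.7.

In these coordinates $\theta=1/\langle Z\operatorname{Im}M\rangle$. Put $b=\theta\langle\operatorname{Im}M\rangle$, so that $\vartheta b^2=\theta$. By Proposition A.7, the variable $q=\|T^2-b\|_w/N$ satisfies $q\prec1$ and $\mathbb Eq^2\prec N^{-\varepsilon_1}$.

Congruence by $T$ replaces each Kronecker delta in $\mathbf c^0$ by $T^2$. The resulting tensor differs from $b^2\mathbf c^0$ by $O_\prec(Nq)$ in $\|\cdot\|_w$. Proposition A.7 therefore gives $\langle x,vx\rangle\prec\langle x,Rx\rangle$ and
$$\mathbb E\Big\|B-\frac{\langle B\operatorname{Im}M\rangle}{\langle\operatorname{Im}M\rangle}\Big\|_v^2+\mathbb E\|\mathbf c-\vartheta\mathbf c^0\|_v^2\prec N^{2-\varepsilon_1}. \tag{A.14}$$
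Since $v\gtrsim N\sum_{a\in I}\psi_a\psi_a^\top$, Theorem 2.1 follows. ∎

We record two more consequences. Let $\ell_\kappa=n_{j_\kappa}\in[N^\kappa,N^{2\kappa}]$. By (A.8) and the comparison above, with probability at least $1-N^{-L}$ for every fixed $L$,
$$\operatorname{Im}\langle g(i\ell_\kappa/N)\rangle\asymp1 . \tag{A.15}$$
Also,
$$(Y-zT^2)^{-1}-(Y-bz)^{-1}=z(Y-bz)^{-1}(T^2-b)(Y-zT^2)^{-1}.$$
For $|z|\lesssim\ell_\kappa/N\lesssim\operatorname{Im}z$, the right side is $w^{1/2}O(\ell_\kappa q)w^{1/2}$. Hence, for such $z$,
$$\|\mathcal S(g(z))-\Sigma\|+|\langle g(z)-M\rangle|\prec N^{-\kappa/4}+\ell_\kappa q . \tag{A.16}$$

### A.7. Proof of Theorem 2.2

Let $\Delta=\operatorname{Re}\Sigma-\vartheta\operatorname{Re}\langle M\rangle$, and consider
$$V_u=\bar D-u\Delta+\sqrt{\sigma^2-u}\;W,\qquad D_u=V_u+\sqrt{\vartheta u}\;W^0,\qquad 0\le u\le N^{-1+\varepsilon/4}.$$
Every energy of $J$ is regular for both matrices, with the same $M$ and $Z$, with $\varepsilon/2$ in place of $\varepsilon$, and with a larger $K$. Indeed, replace $\Sigma$ by $\Sigma-u\Delta/\sigma^2$. The quantities in (A)–(C) then change by $O(\Lambda u/\sigma^2)$.

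We use the preceding results with these constants. Fix $\kappa=\varepsilon_1/40$ and $\ell=\ell_\kappa$.

*Inserting a GOE component.* For $\varphi\in C_c^\infty(\mathbb R)$, let $\Phi=\sum_a\varphi(y_a)$, where $y_a=N(\gamma_a-E)$. Let $F$ be a finite product of such statistics. Each factor is $\prec1$. With $\mathbf c'=\mathbf c-\vartheta\mathbf c^0$,
$$\frac d{du}\mathbb EF(D_u)=-\tfrac12\mathbb E\langle\mathbf c',\nabla^2F\rangle-\mathbb E\,\partial_\Delta F .$$
In the eigenbasis of $D_u$,
$$\partial_A\Phi=N\sum_a\varphi'(y_a)A_{aa},\qquad \partial_A^2\Phi=N^2\sum_{a,b}\frac{\varphi'(y_a)-\varphi'(y_b)}{y_a-y_b}A_{ab}^2 .$$
Split the divided difference as
$$\frac{\varphi'(x)-\varphi'(y)}{x-y}=h(x,y)+\big(\varphi'(x)-\varphi'(y)\big)\operatorname{Re}\frac1{x-y+i\ell},\qquad |h(x,y)|\lesssim\frac{\ell^2}{|x-i|^3|y-i|^3}.$$
The eigenvalues of $v$ are $N/|y_a-i|$, and $\sum_a|y_a-i|^{-1}=\langle v\rangle\prec1$. By Cauchy–Schwarz, the terms containing $h$, and those containing a product of two first derivatives, are $\prec\ell^2\|\mathbf c'\|_v$.

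The remaining terms, including the drift, are multiples $O_\prec(1)$ of
$$N\sum_a\varphi'(y_a)\Big\langle\psi_a,\Big(\operatorname{Re}\big[\mathcal S(g)-\vartheta\langle g\rangle-\vartheta g/N\big]-\Delta\Big)\psi_a\Big\rangle,\qquad g=g\Big(\frac{y_a+i\ell}N\Big).$$
By (A.16) and the choice of $\Delta$, this is $\prec N(N^{-\kappa/4}+\ell q)$. Together with (A.14),
$$\Big|\frac d{du}\mathbb EF(D_u)\Big|\prec N^{1-\kappa/4}.$$
Take $s=\ell_{\kappa/20}/N$. Then $\mathbb EF(D)-\mathbb EF(D_s)\to0$.

*Statistics of $D_s$.* We use the following theorem [8, Theorem 2.2].

> Let $V$ be deterministic with polynomially bounded norm. Suppose that $\operatorname{Im}\langle(V-x-i\eta)^{-1}\rangle\asymp1$ for $|x-E|\le\eta^*$ and $\eta_*\le\eta\le10$. Suppose also that, for some $\delta>0$, we have $\eta_*\ge N^{-1+\delta}$, $\eta^*\le N^{-\delta}$ and $N^\delta\eta_*\le t\le N^{-\delta}(\eta^*)^2$. Rescale the eigenvalues of $V+\sqrt t\,W^0$ at $E$ by the density of the free convolution of the spectrum of $V$ with the semicircle law of variance $t$. Then their correlation functions agree with those of the GOE, on smooth compactly supported test functions, up to $O(N^{-c})$.

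Apply it conditionally on $V=V_s$, with $t=\vartheta s$, $\eta_*=\ell_{\kappa/80}/N$ and $\eta^*=N^{-1/4}$. The hypothesis holds at height $\eta_*$ throughout $J$, by (A.15) at every energy. It extends to larger $\eta$ by the Poisson integral.

The Stieltjes transform of the free convolution at $E+z$ is the unique solution in the upper half-plane of
$$\mu=\langle(V_s-E-z-t\mu)^{-1}\rangle .$$
By (A.16), with probability $1-O(N^{-c})$, the right side is $\langle M\rangle+O(N^{-c})$. This holds uniformly for small $z$ and for $\mu$ in a fixed small disc around $\langle M\rangle$. The solution therefore lies in that disc, and the density at $E$ is $\rho+O(N^{-c})$. The exceptional event contributes $o(1)$, since $F\prec1$.

Thus $\mathbb EF(D)$ has the GOE limit. Products of smooth linear statistics determine the sums over distinct indices for product test functions, by inclusion–exclusion. Uniform approximation extends this to all continuous compactly supported $O$. ∎
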